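\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\epsilon}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\polylog}{\mathrm{polylog}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\slack}{\mathrm{slack}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\R}{\mathbb{R}}

\begin{document}
\sloppy

\title{Two Variables per Inequality in Near-Linear Time\\ via Shallow Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a system of $m$ linear inequalities in $n$ variables, with two variables per inequality, can be solved to additive accuracy $\eps$ in $m\cdot\polylog(mW/\eps)$ time, where $W$ bounds the coefficients and the solution. The best previous bound we know of is $\tO(m+n^{3/2})$. Our algorithm is a randomized blackbox reduction to shortest paths, so it also runs in parallel with near-linear work and $n^{1/2+o(1)}$ depth. It solves discounted deterministic Markov decision processes within the same bounds. The central step carries the reduction to \emph{shallow graphs} of Haeupler, Jiang and Saranurak \cite{HJS25} from shortcuts to linear inequalities.
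\end{abstract}

\section{Introduction}

Linear inequalities with \emph{two variables per inequality} (2VPI) form one of the oldest special cases of linear programming to be studied with graph algorithms. They contain difference constraints $x_v-x_u\le c$, and hence negative-weight shortest paths. They also contain discounted deterministic Markov decision processes, and they are the dual constraints of generalized flow. Three nonzero coefficients per inequality already express every linear program.

Building on the loop residues of Shostak \cite{Sho81}, Aspvall and Shiloach \cite{AS80} decided 2VPI feasibility in polynomial time, and Megiddo \cite{Meg83} did so in strongly polynomial time. The strongly polynomial bound was then lowered, up to logarithmic factors, to $mn^2$ \cite{CM94,HN94}, to $mn+n^3$ with randomization \cite{CM94}, and to $mn+m^{3/4}n^{3/2}$ \cite{Kar22}.

One can do better if the running time may depend polylogarithmically on the magnitudes and on the accuracy. Interior point methods for generalized flow take time $\tO(m^{3/2})$ \cite{DS08}, $\tO(m\sqrt n)$ \cite{LS14}, and most recently $\tO(m+n^{3/2})$ \cite{JKLS25}.\footnote{Throughout, $\tO(\cdot)$ hides factors polynomial in $\log(mW/\eps)$.} On sparse systems, all three bounds are $n^{3/2}$.

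Difference constraints had a similar $m\sqrt n$ barrier \cite{Gol95} until Bernstein, Nanongkai and Wulff-Nilsen \cite{BNW22} solved them in near-linear time. Their method, like the almost-linear time algorithm for minimum-cost flow \cite{CKL22}, is built for edges that do not scale what passes through them. An inequality $x_v\le\gamma x_u+c$ does scale it, and a cycle of such inequalities can contract or expand. To our knowledge it has remained open whether general 2VPI systems can be solved in near-linear time, or in time $m^{1+o(1)}$. We show that they can.

\begin{theorem}[Informal version of Theorem~\ref{thm:monotone} and Corollary~\ref{cor:general}]\label{thm:intro}
Let $Ax\le c$ be a 2VPI system with integer entries of absolute value at most $W$, and let $\eps\in(0,1)$. There is a randomized algorithm that either finds $x$ with $Ax\le c+\eps\mathbf 1$, or reports that the system has no solution in $[-W,W]^n$. It is correct with high probability, and has $\tO(m)$ work and $\tO(n^{1/2+o(1)})$ depth.
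\end{theorem}

For \emph{monotone} systems, whose inequalities all have the form $x_v\le\gamma x_u+c$ with $\gamma>0$, the output also dominates every solution in the box up to $\eps$. This yields $\eps$-optimal values and policies for discounted deterministic Markov decision processes in $\tO(m)$ time, with polylogarithmic dependence on the horizon $1/(1-\gamma)$ (Appendix~\ref{app:mdp}). Value iteration is linear in the horizon, and the exact algorithm of \cite{MTZ10} takes $O(mn)$ time.

The theorem has two limits. First, it is a bounded-precision result and does not improve the strongly polynomial bounds. Some limit on precision is needed to write the answer in near-linear time, since the solution of $x_1=1$, $2x_{i+1}=x_i$ takes $\Theta(n^2)$ bits as a list of fractions. Second, it does not optimize an arbitrary linear objective, so it does not solve capacitated generalized flow.

\paragraph{Technical Overview.}
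It suffices to treat monotone systems, which we view as digraphs. We relax every inequality by $\theta$, keep a point $y$ of the relaxed polytope, and shrink $\theta$ geometrically. Suppose we know, within a factor of $2$, how far each coordinate of $y$ can move up or down inside the polytope. We call this its \emph{room}. Once each variable is measured in units of its room, the inequalities behave locally like difference constraints. One shortest path computation then lowers $\theta$ by a constant factor.

The upward room is the greatest solution $b^*$ of a system $b(v)\le\gamma_e b(u)+s_e$ with all $s_e>0$. We start from a tiny solution $b$ and grow it multiplicatively. Give each edge a \emph{cost} $r$, its slack relative to $b(v)$, and a \emph{length} $\ell$, the fraction of $b(v)$ supplied by the constant $s_e$. Scaling all of $b$ by $1+\eta$ uses up to $\eta\ell$ of an edge's relative slack, so growth is obstructed by walks that are long and cheap. We call the last vertex of such a walk \emph{deep}. A long cheap walk also damps whatever happens at its start, so a deep vertex has a ratio $b^*/b$ well below the largest one. We can therefore freeze the deep vertices, grow the vertices far from them, and reduce the largest ratio.

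It remains to find the deep vertices, up to a polylogarithmic gap in cost. The natural attempt is to maximize the \emph{excess} $\ell(P)-r(P)$ over walks $P$ ending at each vertex. This fails in general. A cycle can make the excess infinite, and a walk can collect a huge excess early and then cross very expensive edges. The attempt does work if the graph is \emph{shallow}, meaning that all walks have bounded excess.

Haeupler, Jiang and Saranurak \cite{HJS25} faced the same situation with shortcuts: their oracle works only when the reachability diameter is small. They use a low-diameter decomposition to get an ordered sequence of clusters. They then merge neighboring blocks of the sequence, calling the oracle after each merge, so that it only ever sees shallow graphs. We use this scheme with an oracle that deletes deep vertices instead of adding edges. A low-diameter cluster is either shallow or consists entirely of deep vertices. The union of two consecutive shallow blocks is shallow with a worse constant, and one oracle call restores the constant.

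\paragraph{Sources of ideas.}
Sections~\ref{sec:dag} and~\ref{sec:general} follow the two reductions of \cite{HJS25}. Our dichotomy for clusters is a relative of the argument in \cite{BNW22} that a very negative path in a low-diameter cluster closes into a negative cycle. Sampling several decompositions so that a fixed path survives in one of them is also standard in that line of work \cite{ABC24}. Shrinking a uniform relaxation is classical scaling \cite{Gol95}, and taking a step in locally rescaled coordinates is the idea behind affine scaling \cite{Dik67}. The existence of greatest solutions \cite{CV72} and the reduction to monotone systems \cite{ERW89,HMNT93} are known. Our contribution is the reduction from feasibility to rooms and from rooms to deep vertices, together with the notion of shallowness that lets \cite{HJS25} apply.

\section{Preliminaries}

\paragraph{Asymptotic notation.}
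We assume that $W\ge2$ is an integer, that $\eps\in(0,1)$ is a power of two, and that $n=O(m)$. Let $\Lambda=\log(mW/\eps)$. \emph{With high probability} means with probability at least $1-2^{-c\Lambda}$ for any desired constant $c$. An algorithm is \emph{efficient} if it has $\tO(m)$ work and $\tO(n^{1/2+o(1)})$ depth. All arithmetic is exact, on rationals of $\poly(\Lambda)$ bits. A collection of numbers is \emph{short} if they are integer multiples of a common $1/N$, where $N$ and their absolute values are at most $2^{O(\Lambda)}$.

\paragraph{Graphs and walks.}
Graphs are directed and may have loops and parallel edges. A walk may be empty and may repeat vertices and edges. For a function $f$ on edges, $f(P)$ is its sum over the walk $P$, with multiplicity. For $f\ge0$, we write $\dist_f(X,v)$ for the least value of $f$ on a walk from the set $X$ to $v$, or $\infty$ if there is none. A vertex set has \emph{weak $f$-diameter} at most $d$ in $G$ if each of its vertices can reach each other one by a walk of $G$ with $f$-value at most $d$. Inequalities, products and quotients of vectors are taken coordinatewise.

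\paragraph{Monotone systems.}
A \emph{monotone system} is a graph $G=(V,E)$ in which each edge $e=(u,v)$ has a \emph{gain} $\gamma_e>0$ and an \emph{offset} $c_e$. The edge stands for the inequality $x(v)\le\gamma_e x(u)+c_e$. The system is \emph{$W$-bounded} if all gains and offsets are fractions with numerator and denominator of absolute value at most $W$.

\paragraph{Shortest paths and decompositions.}
We use two known results.

\begin{lemma}[\cite{FHL25}, building on \cite{BNW22,ABC24,CF23,RHM23}]\label{lem:sssp}
There is an efficient randomized algorithm that, given a graph with short, possibly negative edge weights and a source, returns with high probability a shortest path tree or a negative cycle.
\end{lemma}

Both kinds of output can be checked. So $O(\Lambda)$ repetitions give the stated success probability even on very small graphs, and we may run the algorithm on many disjoint subgraphs at once. By adding a source, Lemma~\ref{lem:sssp} computes $\dist_f(X,\cdot)$. In the same way, for weights $\omega$ it either finds a negative cycle or computes the \emph{walk minima}
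\[
\phi(v)=\min\{\omega(P): P\text{ is a walk ending at }v\}.
\]
These satisfy $\phi\le0$ and $\phi(v)\le\phi(u)+\omega(e)$ for every edge $e=(u,v)$.

\begin{lemma}[\cite{ABC24}, in the ordered form stated in \cite{FHL25}]\label{lem:ldd}
There is an efficient randomized algorithm that, given a graph with polynomially bounded nonnegative integer weights $f$ and a parameter $d\ge1$, returns an ordered partition $(V_1,\dots,V_z)$ of the vertices such that
\begin{enumerate}
\item each $V_i$ has weak $f$-diameter at most $d$, and
\item each edge $e$ is \emph{backward}, that is, goes from some $V_j$ to some $V_i$ with $i<j$, with probability $O(f(e)\log^2 n/d+n^{-8})$.
\end{enumerate}
\end{lemma}

Each call to a randomized subroutine uses fresh random bits. There are at most $2^{O(\Lambda)}$ calls, so by a union bound we may assume that all high probability guarantees hold.

\section{Reduction to Shortest Paths}

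\begin{theorem}\label{thm:monotone}
There is an efficient randomized algorithm that, given a $W$-bounded monotone system and $\eps$, does one of the following with high probability.
\begin{enumerate}
\item It correctly reports that the system has no solution in $[-W,W]^V$.
\item It returns $x$ with $x(v)\le\gamma_e x(u)+c_e+\eps$ for every edge $e=(u,v)$. Moreover, $x\ge x'-\eps\mathbf 1$ for every solution $x'\in[-W,W]^V$.
\end{enumerate}
\end{theorem}

General systems follow by a known doubling of the variables, given in Appendix~\ref{app:general}.

\begin{corollary}\label{cor:general}
Let $Ax\le c$ have integer entries of absolute value at most $W$ and at most two nonzero entries in each row of $A$. There is an efficient randomized algorithm that, with high probability, either correctly reports that there is no solution in $[-W,W]^n$, or returns $x$ with $Ax\le c+\eps\mathbf 1$ and $\|x\|_\infty\le W+\eps$.
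\end{corollary}

Sections~\ref{sec:dag} and~\ref{sec:general} solve the graph problem of finding deep vertices. Section~\ref{sec:room} uses it to estimate rooms, and Section~\ref{sec:feas} proves Theorem~\ref{thm:monotone}.

\subsection{Deep Vertices in Clustered DAGs}\label{sec:dag}

In this subsection and the next, each edge has a \emph{cost} $r(e)\ge0$ and a \emph{length} $\ell(e)\ge0$, and these numbers are short.

\begin{definition}
A vertex is \emph{$(B,h)$-deep} if it is the last vertex of a walk $P$ with $r(P)\le B$ and $\ell(P)\ge h$. The \emph{excess} of a walk $P$ is $\ell(P)-r(P)$. A graph is \emph{$D$-shallow} if all its walks have excess at most $D$.
\end{definition}

A vertex that is deep in a subgraph is deep in the whole graph. If $u$ is $(B,h)$-deep and there is a walk of cost at most $B'$ from $u$ to $v$, then $v$ is $(B+B',h)$-deep.

\begin{lemma}\label{lem:dag}
Let $G$ have edge lengths at most $3$. Let $(V_1,\dots,V_z)$ be an ordered partition of its vertices into sets of weak $r$-diameter at most $d$ in $G$, and let $H$ be $G$ without the backward edges. There is an efficient algorithm that finds a set $Y$ such that $H-Y$ is $1$-shallow and every vertex of $Y$ is $(d+8,1)$-deep in $G$.
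\end{lemma}

The following observation is the reason shallow graphs are easy.

\begin{lemma}\label{lem:suffix}
Suppose edge lengths are at most $3$. Let $P$ be a walk of excess greater than $1$ whose proper prefixes all have excess at most $D$. Then the last vertex of $P$ is $(D+3,1)$-deep.
\end{lemma}

\begin{proof}
Since $\ell(P)>1$, there is a shortest suffix $R$ of $P$ with $\ell(R)\ge1$. It is nonempty and has $\ell(R)<4$. The part of $P$ before $R$ has excess at most $D$, so $\ell(R)-r(R)>1-D$. Hence $r(R)<D+3$.
\end{proof}

\paragraph{The oracle for shallow graphs.}
Given a $D$-shallow graph $G_0$, the oracle $\cA_0$ computes the walk minima $\phi$ for the weights $r-\ell$ and returns $Y_0=\{v:\phi(v)<-1\}$. These are exactly the last vertices of walks with excess greater than $1$. So $G_0-Y_0$ is $1$-shallow, and every vertex of $Y_0$ is $(D+3,1)$-deep by Lemma~\ref{lem:suffix}.

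\paragraph{Algorithm.}
We now prove Lemma~\ref{lem:dag}. First test each $H[V_i]$ for being $1$-shallow, by computing its walk minima for $r-\ell$. The test fails if there is a negative cycle or a value below $-1$. Let $Y$ be the union of the clusters $V_i$ that fail.

A \emph{level-$j$ block} is a set $\bigcup_{(t-1)2^j<i\le t2^j}V_i$ for a positive integer $t$, where $V_i=\emptyset$ for $i>z$. For $j=1,\dots,\lceil\log_2 z\rceil$, let $H_j$ be the disjoint union of the graphs $H[Z]-Y$ over all level-$j$ blocks $Z$. Call $\cA_0$ on $H_j$ and add its output to $Y$.

\paragraph{Correctness (shallowness).}
We claim that after round $j$, the graph $H[Z]-Y$ is $1$-shallow for every level-$j$ block $Z$. For $j=0$ this holds by the initial test. For $j\ge1$, the block $Z$ consists of two level-$(j-1)$ blocks, and $H$ has no edge from the second to the first. A walk in $H_j$ therefore stays in one of the two, or consists of a walk in the first, a single edge, and a walk in the second. Its excess is at most $1+3+1$. So $H_j$ is $5$-shallow, the call to $\cA_0$ is valid, and the claim follows. At the last level there is a single block, so $H-Y$ is $1$-shallow.

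\paragraph{Correctness (only deep vertices are deleted).}
Vertices returned by $\cA_0$ are $(8,1)$-deep. Suppose $V_i$ fails the initial test. Among the walks in $H[V_i]$ with excess greater than $1$, take one with the fewest edges. By Lemma~\ref{lem:suffix} with $D=1$, its last vertex is $(4,1)$-deep. That vertex reaches all of $V_i$ in $G$ at cost at most $d$, so every vertex of $V_i$ is $(d+4,1)$-deep in $G$.

\paragraph{Complexity.}
There are $O(\log n)$ rounds of calls to Lemma~\ref{lem:sssp}, and each round works on disjoint subgraphs of $G$. This proves Lemma~\ref{lem:dag}.

\subsection{Deep Vertices in General Graphs}\label{sec:general}

\begin{lemma}\label{lem:deep}
There are a number $B=O(\log^2 n)$ and an efficient randomized algorithm with the following guarantee. Given a graph with short nonnegative costs and lengths, it returns with high probability a set $X$ that contains every $(1,3)$-deep vertex and contains only $(B,1)$-deep vertices.
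\end{lemma}

\paragraph{Algorithm.}
Replace each length by $\min\{\ell(e),3\}$. This keeps every $(1,3)$-deep vertex $(1,3)$-deep and makes no new vertex deep. By adding isolated vertices, assume that $n$ exceeds a large constant.

Form a graph $G'$ from the non-loop edges of cost at most $1$, keeping only the cheapest edge for each ordered pair of vertices. Give it the weights $f(e)=\lceil n^2r(e)\rceil$. Let $d=c_0\lceil\log n\rceil^2$ for a large constant $c_0$, and repeat the following $\Theta(\Lambda)$ times independently.
\begin{enumerate}
\item Apply Lemma~\ref{lem:ldd} to $G'$ with weights $f$ and parameter $dn^2$. Since $r\le f/n^2$, the parts have weak $r$-diameter at most $d$ in $G$.
\item Apply Lemma~\ref{lem:dag} to $G$ and this ordered partition.
\end{enumerate}
Let $Y$ be the union of the resulting sets, and return $X=\{v:\dist_r(Y,v)\le1\}$.

\paragraph{Correctness.}
All vertices of $Y$ are $(d+8,1)$-deep, so all vertices of $X$ are $(B,1)$-deep for $B=d+9$.

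For each $(1,3)$-deep vertex $v$, fix in advance one walk $P$ ending at $v$ with $r(P)\le1$ and $\ell(P)\ge3$. Whether an edge is backward depends only on its endpoints. The walk uses at most $n^2$ distinct ordered pairs, and the corresponding edges of $G'$ have total weight at most $n^2r(P)+n^2\le2n^2$. So in one repetition, $P$ contains a backward edge with probability $O(\log^2n/d+n^{-6})\le1/2$.

With high probability, each of these at most $n$ walks has no backward edge in some repetition. In that repetition $P$ lies in the graph $H$ of Lemma~\ref{lem:dag}. Its excess is at least $2$, so it meets $Y$. The rest of $P$ costs at most $1$, and hence $v\in X$.

\paragraph{Complexity.}
The algorithm makes $O(\Lambda)$ calls to Lemmas~\ref{lem:ldd} and~\ref{lem:dag} and one further shortest path computation. This proves Lemma~\ref{lem:deep}.

\subsection{Reducing Room Estimation to Deep Vertices}\label{sec:room}

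Consider a monotone system with positive offsets $s_e$, in which every vertex has a loop of gain $1/2$. Call $b\in\R^V$ \emph{admissible} if $b(v)\le\gamma_e b(u)+s_e$ for every edge $e=(u,v)$. Admissible vectors form a closed set that contains $0$, is closed under coordinatewise maximum, and is bounded above because of the loops. So there is a greatest admissible vector $b^*$, which we call the \emph{room} of the system.

\begin{lemma}\label{lem:room}
Let $U=2^{O(\Lambda)}$ be a power of two such that $\gamma_e\le U$ and $1/U\le s_e\le U$ for all edges. There is an efficient randomized algorithm that returns with high probability an admissible $b$ with $b\ge b^*/2$ and $b\ge(1/U)\mathbf 1$. The entries of $b$ are dyadic, and their bit length is $\poly(\Lambda)$ regardless of the bit length of the input.
\end{lemma}

\paragraph{Algorithm.}
Let $B$ be as in Lemma~\ref{lem:deep}. Let $\eta$ be the largest power of two that is at most $1/(400(B+3))$, and let $N=2U^2$. Start with $b=(1/U)\mathbf 1$, which is admissible, and run $\lceil4\ln(N)/\eta\rceil$ rounds. Each round keeps $b$ admissible and does not decrease it, so $1/U\le b(v)\le b^*(v)\le2U$ throughout.

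\paragraph{The algorithm for one round.}
For each edge $e=(u,v)$, define
\[
g(e)=\frac{\gamma_e b(u)}{b(v)},\qquad
r(e)=g(e)+\frac{s_e}{b(v)}-1,\qquad
\ell(e)=\min\Bigl\{1,\frac{s_e}{b(v)}\Bigr\}.
\]
Admissibility says that $r(e)\ge0$. We also have $\ell(e)\ge1/N$ and
\begin{equation}\label{eq:gain}
1-\ell(e)\le g(e)\le 1+r(e)-\ell(e)\le \exp\bigl(r(e)-\ell(e)\bigr).
\end{equation}
For $\alpha\in\R^V$, dividing each inequality by $b(v)$ shows that
\begin{equation}\label{eq:adm}
b\cdot(\mathbf 1+\alpha)\text{ is admissible}\iff \alpha(v)\le g(e)\alpha(u)+r(e)\ \text{ for all }e=(u,v).
\end{equation}
Rescale and round to the short numbers $\bar r(e)=\lfloor Nr(e)/(4\eta)\rfloor/N$ and $\bar\ell(e)=\lceil8N\ell(e)\rceil/N$. Since $1/N\le\ell(e)\le1$, they satisfy
\begin{equation}\label{eq:round}
4\eta\,\bar r(e)\le r(e)\le4\eta\bigl(\bar r(e)+\ell(e)\bigr),\qquad
8\ell(e)\le\bar\ell(e)\le\min\{9\ell(e),8\}.
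\end{equation}
The round has four steps.
\begin{enumerate}
\item Compute $X$ by Lemma~\ref{lem:deep}, with costs $\bar r$ and lengths $\bar\ell$.
\item Compute the walk minima $\phi$ of $G-X$ for the weights $16\bar r-\bar\ell$. Set $\phi=0$ on $X$.
\item Compute $\psi(v)=\min\{1,\,2\,\dist_{\bar r}(X,v)\}$ in $G$.
\item Set $\alpha(v)=\eta\cdot\max\{0,\,\psi(v)+\phi(v)/8\}$, and replace $b$ by $b\cdot(\mathbf 1+\alpha)$.
\end{enumerate}

\paragraph{Correctness (the walk minima exist).}
The graph $G-X$ has no $(1,3)$-deep vertex, so each of its walks with $\bar r\le1$ has $\bar\ell<3$. Take any walk $P$ in $G-X$, and repeatedly cut off its shortest prefix with $\bar r>1$. This produces at most $\bar r(P)$ pieces and a remainder with $\bar r\le1$. Each piece is a walk with $\bar r\le1$ followed by one edge, so it has $\bar\ell<3+8$. Therefore
\[
\bar\ell(P)\le11\,\bar r(P)+3 .
\]
It follows that step~2 meets no negative cycle and that $-3\le\phi(v)\le0$ for all $v$. In particular $0\le\alpha(v)\le\eta$, and $\alpha=0$ on $X$.

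\paragraph{Correctness (admissibility).}
We check \eqref{eq:adm} for an edge $e=(u,v)$. If $\alpha(v)=0$ there is nothing to prove, so assume $\alpha(v)>0$ and hence $v\notin X$. If $u\in X$, then $\alpha(v)\le\eta\psi(v)\le2\eta\bar r(e)\le r(e)$. Otherwise $e$ is an edge of $G-X$, and
\[
\psi(v)\le\psi(u)+2\bar r(e),\qquad \phi(v)/8\le\phi(u)/8+2\bar r(e)-\bar\ell(e)/8 .
\]
Add these and multiply by $\eta$. Then \eqref{eq:round}, the bound $0\le\alpha(u)\le\eta$, and \eqref{eq:gain} give
\[
\alpha(v)\le\alpha(u)+r(e)-\eta\ell(e)\le(1-\ell(e))\alpha(u)+r(e)\le g(e)\alpha(u)+r(e).
\]

\paragraph{Correctness (progress).}
Let $\rho=b^*/b\ge\mathbf 1$ at the start of the round, and let $M=\max_v\rho(v)$. We show that if $M\ge2$, then after the round every ratio is at most $M/(1+\eta/2)$.

If $\psi(v)=1$, then $\alpha(v)\ge5\eta/8$ and the claim holds at $v$. Otherwise $\dist_{\bar r}(X,v)<1/2$, so $v$ is $(B+1,1)$-deep for $\bar r$ and $\bar\ell$. Take a walk that shows this, and let $R$ be its shortest suffix with $\bar\ell(R)\ge1$. Then $\bar\ell(R)<9$ and $\bar r(R)\le B+1$, so \eqref{eq:round} gives
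\[
\tfrac19\le\ell(R)\le\tfrac98,\qquad r(R)\le4\eta(B+3)\le\tfrac1{100}.
\]
Since $b^*$ is admissible, the vector $\rho-\mathbf 1\ge0$ satisfies the inequalities in \eqref{eq:adm}. Compose them along $R$. By \eqref{eq:gain}, the product of $g$ over $R$ is at most $\exp(r(R)-\ell(R))$, and its product over any suffix is at most $\exp(r(R))$. Thus
\[
\rho(v)-1\le \exp\bigl(r(R)-\ell(R)\bigr)(M-1)+\exp\bigl(r(R)\bigr)\,r(R)\le0.905\,(M-1)+0.011 .
\]
For $M\ge2$ this gives $\rho(v)\le0.96M\le M/(1+\eta/2)$. The round does not increase $\rho(v)$, so the claim follows.

Initially $M\le2U^2=N$, and $M$ never increases. Since $\ln(1+\eta/2)\ge\eta/4$, we have $M\le2$ after the last round.

\paragraph{Complexity.}
There are $O(\Lambda\log^2n)$ rounds. Each makes one call to Lemma~\ref{lem:deep} and two calls to Lemma~\ref{lem:sssp}. Every $\alpha(v)$ is a multiple of the power of two $\eta/(8N)$, so a round adds $O(\Lambda)$ bits to each entry of $b$. This proves Lemma~\ref{lem:room}.

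\subsection{Reducing Feasibility to Room Estimation}\label{sec:feas}

We now prove Theorem~\ref{thm:monotone}. Add two loops at every vertex, one with gain $1/2$ and offset $W/2$, and one with gain $2$ and offset $W$. For $\theta\ge0$ and $e=(u,v)$, let
\[
\slack_\theta(x,e)=\gamma_e x(u)+c_e+\theta-x(v),\qquad
\cP_\theta=\{x:\slack_\theta(x,e)\ge0\text{ for all }e\}.
\]
The new loops say that $-W-\theta\le x(v)\le W+2\theta$. So $\cP_0$ is the set of solutions in $[-W,W]^V$.

\paragraph{Algorithm.}
We maintain a number $\theta$ and a point $y$ with
\begin{equation}\label{eq:inv}
\slack_\theta(y,e)\ge\theta/64\quad\text{for all }e .
\end{equation}
This holds initially for $y=0$ and $\theta=2W$. While $\theta>\eps$, we run a phase that either shows $\cP_0=\emptyset$ or restores \eqref{eq:inv} with $\theta$ replaced by $63\theta/64$.

\paragraph{The algorithm for one phase.}
Let $s_e=\slack_\theta(y,e)$. For a vector $p$, we have $y+p\in\cP_\theta$ exactly when $p(v)\le\gamma_e p(u)+s_e$ for all $e=(u,v)$. For a vector $q$, we have $y-q\in\cP_\theta$ exactly when $q(u)\le q(v)/\gamma_e+s_e/\gamma_e$ for all $e=(u,v)$. The second system is a monotone system on the reversed graph.

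Both systems have a loop of gain $1/2$ at each vertex. By \eqref{eq:inv} and the bounds on $y$, their gains and offsets lie between $2^{-O(\Lambda)}$ and $2^{O(\Lambda)}$. So Lemma~\ref{lem:room} gives positive vectors $p,q$ with
\begin{equation}\label{eq:box}
y+p\in\cP_\theta,\qquad y-q\in\cP_\theta,\qquad y-2q\le x\le y+2p\ \text{ for all }x\in\cP_\theta .
\end{equation}
Define
\[
w=p+q,\qquad z=y+(p-q)/2,\qquad S_e=\slack_\theta(z,e).
\]
Choose short dyadic weights $\omega$ such that, for every $e=(u,v)$,
\begin{equation}\label{eq:omega}
S_e/2-\theta/16\;\le\; w(v)\,\omega(e)\;\le\; S_e/2-\theta/32 .
\end{equation}
This is possible because $\theta$ and the entries of $w$ lie between $2^{-O(\Lambda)}$ and $2^{O(\Lambda)}$, and $|S_e|\le2^{O(\Lambda)}$.

Compute the walk minima $\phi$ for $\omega$. If there is a negative cycle, or some $\phi(v)<-1/4$, report that $\cP_0=\emptyset$. Otherwise replace $y$ by $z+w\cdot(\phi+\tfrac18\mathbf 1)$ and $\theta$ by $63\theta/64$.

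The analysis rests on the fact that, near $z$, the system looks like a system of difference constraints.

\begin{lemma}\label{lem:local}
For every edge $e=(u,v)$ we have $S_e\ge0$. For every $\alpha\in[-1/8,1/8]^V$,
\[
\tfrac34S_e\;\le\;\slack_\theta(z+w\alpha,e)-w(v)\bigl(\alpha(u)-\alpha(v)\bigr)\;\le\;\tfrac54S_e .
\]
\end{lemma}

\begin{proof}
Let $\Delta_e=\gamma_e w(u)-w(v)$. For every vector $\alpha$,
\[
\slack_\theta(z+w\alpha,e)=S_e+\Delta_e\,\alpha(u)+w(v)\bigl(\alpha(u)-\alpha(v)\bigr).
\]
The constant vectors $\alpha=\pm\frac12\mathbf 1$ give the points $y+p$ and $y-q$, which lie in $\cP_\theta$. Hence $|\Delta_e|\le2S_e$. So $S_e\ge0$, and $|\Delta_e\alpha(u)|\le S_e/4$ whenever $|\alpha(u)|\le1/8$.
\end{proof}

\paragraph{Correctness (reports of infeasibility).}
Suppose $x^*\in\cP_0$. Since $\cP_0\subseteq\cP_\theta$, \eqref{eq:box} gives $|x^*(v)-z(v)|\le\frac32w(v)$ for all $v$. So the vector $\alpha^*=(x^*-z)/(16w)$ lies in $[-1/8,1/8]^V$. Slack is affine in the point and $\slack_\theta(x^*,e)\ge\theta$, so
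\[
\slack_\theta(z+w\alpha^*,e)\ge\tfrac{15}{16}S_e+\tfrac1{16}\theta .
\]
Combining this with the upper bound of Lemma~\ref{lem:local} and with \eqref{eq:omega},
\[
w(v)\bigl(\alpha^*(v)-\alpha^*(u)\bigr)\le\tfrac5{16}S_e-\tfrac1{16}\theta\le w(v)\,\omega(e).
\]
Thus every walk from a vertex $a$ to a vertex $a'$ has $\omega$-weight at least $\alpha^*(a')-\alpha^*(a)\ge-1/4$. There is no negative cycle and $\phi(v)\ge-1/4$ for all $v$, so the phase does not report infeasibility.

\paragraph{Correctness (the invariant).}
If the phase does not report infeasibility, then $\alpha=\phi+\frac18\mathbf 1$ lies in $[-1/8,1/8]^V$ and satisfies $\alpha(u)-\alpha(v)\ge-\omega(e)$. By the lower bound of Lemma~\ref{lem:local} and by \eqref{eq:omega},
\[
\slack_\theta(z+w\alpha,e)\ge\tfrac34S_e-\tfrac12S_e+\tfrac1{32}\theta\ge\tfrac1{32}\theta .
\]
Lowering $\theta$ by $\theta/64$ leaves slack at least $\theta/64$, so \eqref{eq:inv} is restored.

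\paragraph{Moving to the top.}
When the phases end, $\eps/2\le\theta\le\eps$ and $y\in\cP_\theta$. Keep $\theta$ fixed and repeat the following $\Theta(\Lambda)$ times: compute $p$ for the current $y$ as above, and replace $y$ by $y+p/2$.

The new point is the midpoint of $y$ and a point of $\cP_\theta$, so each slack at most halves. All slacks therefore stay above $2^{-O(\Lambda)}$, and Lemma~\ref{lem:room} continues to apply. Let $x^{\max}$ be the greatest point of $\cP_\theta$. Since $x^{\max}-y\le2p$, each step multiplies every coordinate of $x^{\max}-y$ by at most $3/4$. These coordinates start at $O(W)$, so in the end $y\ge x^{\max}-\eps\mathbf 1$. We return $x=y$. It lies in $\cP_\eps$, and $x^{\max}\ge x'$ for every $x'\in\cP_0$.

\paragraph{Complexity.}
In total there are $O(\Lambda)$ calls to Lemma~\ref{lem:room} and $O(\Lambda)$ further calls to Lemma~\ref{lem:sssp}. Each update adds to $y$ a dyadic vector whose entries have $\poly(\Lambda)$ bits, with a bound that does not depend on the bit length of $y$. So all numbers have $\poly(\Lambda)$ bits, and the algorithm is efficient. This proves Theorem~\ref{thm:monotone}.

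\begin{thebibliography}{HMNT93}

\bibitem[ABC+24]{ABC24}
V.~Ashvinkumar, A.~Bernstein, N.~Cao, C.~Grunau, B.~Haeupler, Y.~Jiang, D.~Nanongkai, and H.-H. Su.
Parallel, distributed, and quantum exact single-source shortest paths with negative edge weights. In \emph{ESA}, 2024.

\bibitem[AS80]{AS80}
B.~Aspvall and Y.~Shiloach.
A polynomial time algorithm for solving systems of linear inequalities with two variables per inequality. \emph{SIAM J. Comput.}, 9(4), 1980.

\bibitem[BNW22]{BNW22}
A.~Bernstein, D.~Nanongkai, and C.~Wulff-Nilsen.
Negative-weight single-source shortest paths in near-linear time. In \emph{FOCS}, 2022.

\bibitem[CF23]{CF23}
N.~Cao and J.~T. Fineman.
Parallel exact shortest paths in almost linear work and square root depth. In \emph{SODA}, 2023.

\bibitem[CKL+22]{CKL22}
L.~Chen, R.~Kyng, Y.~P. Liu, R.~Peng, M.~Probst Gutenberg, and S.~Sachdeva.
Maximum flow and minimum-cost flow in almost-linear time. In \emph{FOCS}, 2022.

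\bibitem[CM94]{CM94}
E.~Cohen and N.~Megiddo.
Improved algorithms for linear inequalities with two variables per inequality. \emph{SIAM J. Comput.}, 23(6), 1994.

\bibitem[CV72]{CV72}
R.~W. Cottle and A.~F. Veinott, Jr.
Polyhedral sets having a least element. \emph{Math. Programming}, 3, 1972.

\bibitem[Dik67]{Dik67}
I.~I. Dikin.
Iterative solution of problems of linear and quadratic programming. \emph{Soviet Math. Doklady}, 8, 1967.

\bibitem[DS08]{DS08}
S.~I. Daitch and D.~A. Spielman.
Faster approximate lossy generalized flow via interior point algorithms. In \emph{STOC}, 2008.

\bibitem[ERW89]{ERW89}
H.~Edelsbrunner, G.~Rote, and E.~Welzl.
Testing the necklace condition for shortest tours and optimal factors in the plane. \emph{Theoret. Comput. Sci.}, 66, 1989.

\bibitem[FHL+25]{FHL25}
N.~Fischer, B.~Haeupler, R.~Latypov, A.~Roeyskoe, and A.~L. Sulser.
A simple parallel algorithm with near-linear work for negative-weight single-source shortest paths. In \emph{SOSA}, 2025. arXiv:2410.20959.

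\bibitem[Gol95]{Gol95}
A.~V. Goldberg.
Scaling algorithms for the shortest paths problem. \emph{SIAM J. Comput.}, 24(3), 1995.

\bibitem[HJS25]{HJS25}
B.~Haeupler, Y.~Jiang, and T.~Saranurak.
Reducing shortcut and hopset constructions to shallow graphs. arXiv preprint, August 2025.

\bibitem[HMNT93]{HMNT93}
D.~S. Hochbaum, N.~Megiddo, J.~Naor, and A.~Tamir.
Tight bounds and 2-approximation algorithms for integer programs with two variables per inequality. \emph{Math. Programming}, 62, 1993.

\bibitem[HN94]{HN94}
D.~S. Hochbaum and J.~Naor.
Simple and fast algorithms for linear and integer programs with two variables per inequality. \emph{SIAM J. Comput.}, 23(6), 1994.

\bibitem[JKLS25]{JKLS25}
S.~Jiang, M.~Kapralov, L.~Li, and A.~Sidford.
Generalized flow in nearly-linear time on moderately dense graphs. In \emph{FOCS}, 2025.

\bibitem[Kar22]{Kar22}
A.~Karczmarz.
Improved strongly polynomial algorithms for deterministic MDPs, 2VPI feasibility, and discounted all-pairs shortest paths. In \emph{SODA}, 2022.

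\bibitem[LS14]{LS14}
Y.~T. Lee and A.~Sidford.
Path finding methods for linear programming: Solving linear programs in $\tO(\sqrt{\mathrm{rank}})$ iterations and faster algorithms for maximum flow. In \emph{FOCS}, 2014.

\bibitem[Meg83]{Meg83}
N.~Megiddo.
Towards a genuinely polynomial algorithm for linear programming. \emph{SIAM J. Comput.}, 12(2), 1983.

\bibitem[MTZ10]{MTZ10}
O.~Madani, M.~Thorup, and U.~Zwick.
Discounted deterministic Markov decision processes and discounted all-pairs shortest paths. \emph{ACM Trans. Algorithms}, 6(2), 2010.

\bibitem[RHM+23]{RHM23}
V.~Rozho\v{n}, B.~Haeupler, A.~Martinsson, C.~Grunau, and G.~Zuzic.
Parallel breadth-first search and exact shortest paths and stronger notions for approximate distances. In \emph{STOC}, 2023.

\bibitem[Sho81]{Sho81}
R.~Shostak.
Deciding linear inequalities by computing loop residues. \emph{J. ACM}, 28(4), 1981.

\end{thebibliography}

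\appendix

\section{From General Systems to Monotone Systems}\label{app:general}

We prove Corollary~\ref{cor:general} using the transformation of \cite{ERW89,HMNT93}, keeping track of the error. Check and discard the rows with no variable, and add the inequalities $\pm x_i\le W$.

Call $x_i$ and $-x_i$ \emph{literals}, and write $\bar\lambda$ for the negation of a literal $\lambda$. Every inequality can be written as $a\lambda+a'\lambda'\le c$ with $0<a,a'\le W$. For an inequality with one variable, take $\lambda=\lambda'$ and split the coefficient in half. Introduce a variable $z(\lambda)$ for each literal, and replace the inequality by the pair
\begin{equation}\label{eq:pair}
z(\lambda)\le\frac{a'}{a}\,z(\bar\lambda')+\frac ca,\qquad
z(\lambda')\le\frac{a}{a'}\,z(\bar\lambda)+\frac c{a'} .
\end{equation}
The result is a $2W$-bounded monotone system with $2n$ variables and $O(m)$ inequalities. Apply Theorem~\ref{thm:monotone} with accuracy $\eps'$, the largest power of two that is at most $\eps/W$.

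A solution $x\in[-W,W]^n$ of the original system gives a solution of the new one in the same box, by letting $z(\lambda)$ be the value of $\lambda$. So a report of infeasibility is correct.

Otherwise we obtain $z$ that satisfies \eqref{eq:pair} up to $\eps'$. Set $x_i=(z(x_i)-z(-x_i))/2$, so that every literal $\lambda$ has value $(z(\lambda)-z(\bar\lambda))/2$. Multiply the two inequalities in \eqref{eq:pair} by $a/2$ and $a'/2$ and add them. This gives $a\lambda+a'\lambda'\le c+(a+a')\eps'/2\le c+\eps$, as required.

\section{Discounted Deterministic Markov Decision Processes}\label{app:mdp}

A discounted deterministic Markov decision process has $n$ states and $m$ actions, with at least one action at each state. An action $e$ at state $v$ has a cost $c_e$, a discount $\gamma_e\in(0,1)$ and a successor state $u_e$. The optimal value is the unique vector with
\[
x^*(v)=\min_{e\text{ at }v}\bigl(c_e+\gamma_e x^*(u_e)\bigr).
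\]
A policy $\pi$ picks one action at each state. Its value $x^\pi$ satisfies the same equation with the minimum replaced by the chosen action.

\begin{corollary}
Suppose all costs and discounts are fractions with numerator and denominator of absolute value at most $W$. There is an efficient randomized algorithm that returns with high probability a vector $x$ and a policy $\pi$ with $\|x-x^*\|_\infty\le\eps$ and $x^\pi\le x^*+\eps\mathbf 1$.
\end{corollary}

\begin{proof}
Every discount is at most $1-1/W$, so $\|x^*\|_\infty\le W^2$. Apply Theorem~\ref{thm:monotone} to the inequalities $x(v)\le\gamma_e x(u_e)+c_e$, with bound $W^2$ and accuracy $\eps'$, the largest power of two that is at most $\eps/(2W^2)$. Since $x^*$ is a solution, the algorithm returns a vector $x\ge x^*-\eps'\mathbf 1$.

Let $\delta=\max\{0,\max_v(x(v)-x^*(v))\}$. The inequality of the optimal action at each state gives $\delta\le(1-1/W)\delta+\eps'$. Hence $\|x-x^*\|_\infty\le W\eps'\le\eps$.

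Let $\pi$ choose at each state $v$ an action $e$ that minimizes $c_e+\gamma_e x(u_e)$. This action satisfies $c_e+\gamma_e x^*(u_e)\le x^*(v)+2W\eps'$. So $\delta'=\max_v(x^\pi(v)-x^*(v))\ge0$ satisfies $\delta'\le(1-1/W)\delta'+2W\eps'$, and therefore $\delta'\le2W^2\eps'\le\eps$.
\end{proof}

\end{document}
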